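\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ot}{\otimes}
\newcommand{\tw}{\otimes_{\mathrm{tw}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\Ci}{C^\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\Ger}{\mathsf{Ger}}
\newcommand{\BAR}{\operatorname{Bar}}
\newcommand{\Jet}{\operatorname{Jet}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

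\begin{document}

\title{Poisson groupoids as classical limits of bialgebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The axioms of a bialgebroid are the non-commutative counterpart of those of a Poisson groupoid. We prove that every Poisson groupoid $G\rightrightarrows M$ is the classical limit of a bialgebroid. There are star products on $G$ and $M$, and differential deformations of the source, target, coproduct and counit, which satisfy the bialgebroid axioms and have invertible Galois maps. No connectedness, regularity or coboundary condition is needed. For smooth affine complex groupoids the result says that the associated closed skew-monoidal category can be deformed in the direction of any multiplicative Poisson structure. The bialgebroid is read off from tensor products of monoids in derived categories of comodules.
\end{abstract}

\maketitle

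\section{Introduction}

A bialgebroid \cite{Tak,Lu,Xu2,KSz} is meant to be the algebra of functions on a groupoid whose spaces of arrows and of objects are both non-commutative. Lu arrived at the axioms by translating those of Weinstein's Poisson groupoids \cite{Wei1}. This leaves a basic existence question: is every Poisson groupoid $G\rightrightarrows M$ the classical limit of a bialgebroid? For the pair groupoid of a Poisson manifold it asks for a star product. When $M$ is a point it asks for a quantization of a Poisson--Lie group. For symplectic groupoids it is a formal version of the programme of \cite{Wei2}, in which $G$ is to be quantized together with its multiplication.

The axioms are awkward to deform directly. The codomain $H\ot_RH$ of the coproduct depends on the unknown products, source and target, and it is not an algebra. Szlach\'anyi \cite{Sz} showed that a bialgebroid over $R$ is the same thing as a closed skew-monoidal structure on the category of $R$-modules with unit $R$. This suggests deforming some simpler categorical datum from which a skew-monoidal structure arises by itself. The datum used here is a monoid in a monoidal category. Its tensor powers carry a bialgebroid by the formulas that Kadison and Szlach\'anyi \cite{KSz} use for depth two extensions. Since an ordinary monoidal category suffices, we may take a derived category, and no higher homotopies have to be strictified afterwards.

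The two extreme cases of the question are the theorems of Kontsevich \cite{Kon} and of Etingof and Kazhdan \cite{EK1,EK2}. Pulmann and \v{S}evera \cite{PS} quantize Poisson Hopf algebras by deforming their nerves, a point of view that we share. Dynamical Poisson groupoids have quantum counterparts in \cite{EV}. Relations between symplectic groupoids and star products on their bases are studied in \cite{Kar,CL}. The infinitesimal problem of deforming the enveloping algebra of a Lie bialgebroid was formulated by Xu \cite{Xu2}; see \cite{Cal} for the triangular case. That problem sees only the formal neighbourhood of $M$ in $G$, whereas a deformation of a Lie algebroid need not come from a deformation of a given groupoid integrating it. Closest to our approach is shifted Poisson geometry. Safronov \cite{Saf} interprets quasi-Poisson groupoids as $1$-shifted Poisson structures on $M/G$ and proposes to quantize them as such. Homotopical quantizations of derived Poisson and coisotropic structures are constructed in \cite{CPTVV,MS,Pri}; see also \cite{AM}. We take from this work the idea of treating $M/G$ and the map $M\to M/G$ separately, though we use none of its theorems. We know of no earlier construction of a bialgebroid from a general Poisson groupoid.

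Our main result (Theorem \ref{thm: main}) answers the question: \emph{every Poisson groupoid has a deformation quantization which is a bialgebroid with invertible Galois maps.} The proof has five ingredients.
1.~A formal argument turns a suitable system of monoids into a bialgebroid (Section \ref{s: monoids}).
2.~Following Tamarkin's method for Lie bialgebras \cite{Tam2}, we attach a differential graded bialgebra $\cH$ to the cochain algebra of the Lie algebroid of $G$. The formality of Hochschild cochains, used only on $M$, provides a comodule algebra $\cA\subset\cH$ (Sections \ref{s: brace} and \ref{s: base}).
3.~Jets of sections of the source map act on $\cH$ (Section \ref{s: action}). It is essential that the action extends to non-invertible jets. The jets through a given arrow then form an affine space, so the topology of $G$ causes no obstruction.
4.~A Koszul complex shows that the derived invariants of a product of translates of $\cA$ deform the functions on the nerve of $G$ (Section \ref{s: flat}).
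5.~A computation at a single arrow identifies the classical limit (Section \ref{s: limit}).
The deep results that we quote are the formality of the braces operad \cite{KS,Tam1,DW} and the theorem of Dolgushev, Tamarkin and Tsygan \cite{DTT}.

\section{Poisson groupoids and their quantizations}

Manifolds are Hausdorff, second countable and of constant dimension. Let $G\rightrightarrows M$ be a Lie groupoid, in which $gg'$ is defined when $s(g)=t(g')$. Let $G_n$ be the manifold of composable strings $(g_1,\dots,g_n)$, with $G_0=M$. The vertices of a string are $x_0=t(g_1)$ and $x_i=s(g_i)$. The Lie algebroid is $A=\ker s_*|_M$, and $\overrightarrow{X}$ is the right invariant multivector field of $X\in\Gamma(\wedge A)$.

A Poisson structure $\pi$ makes $G$ a \emph{Poisson groupoid} if the graph of the multiplication is coisotropic in $G\times G\times\overline G$. We need the following standard facts \cite{Wei1,MX,Xu1,Kos}.
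\begin{itemize}
\item[(P1)] $M$ is coisotropic in $G$, and $\{t^*r,s^*r'\}=0$ for $r,r'\in\Ci(M)$.
\item[(P2)] The formula $[\pi,\overrightarrow X]=\overrightarrow{\delta X}$ defines the differential of a Lie algebroid structure $([\,,]_*,\rho_*)$ on $A^*$. With the differential $d_A$ of $A$, the triple $(\Gamma(\wedge A^*),d_A,[\,,]_*)$ is a dg Gerstenhaber algebra. The anchor $\rho_*$ is a morphism from it to the multivector fields on $M$ with differential $[\pi_M,-]$, for a Poisson structure $\pi_M$.
\item[(P3)] For a local section $\sigma$ of $s$ put $l_\sigma(g)=\sigma(t(g))g$. If $\sigma$ is a \emph{bisection}, that is, if $t\sigma$ is an open embedding, then $l_{\sigma*}\pi-\pi=\overrightarrow{\Lambda_\sigma}$ for a local section $\Lambda_\sigma$ of $\wedge^2A$.
\end{itemize}

Let $q_i:N\to N_i$ be smooth maps. An $\RR\hh$-multilinear map from the spaces $\Ci(N_i)\hh$ to $\Ci(N)\hh$ is a \emph{differential deformation} of $(h_i)\mapsto\prod q_i^*h_i$ if this is its constant term and all its coefficients are polydifferential operators along the $q_i$. A star product is an associative differential deformation of the pointwise product with unit $1$.

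Suppose that $R=\Ci(M)\hh$ and $H=\Ci(G)\hh$ carry star products, and that $\alpha:R\to H$ and $\beta:R^{\mathrm{op}}\to H$ are algebra maps with commuting images. Then $H$ is an $R$-bimodule by $r\cdot h\cdot r'=\alpha(r)\beta(r')h$. Tensor powers have to be completed, as they already do for $\hbar=0$. We write $H^{[n]}$ for the quotient of the Fr\'echet algebra $\Ci(G^n)\hh$ by the closure of the relations that define $H\ot_R\dots\ot_RH$. It is a right $\Ci(G^n)\hh$-module.

\begin{defi}\label{def: quant}
A \emph{quantization} of $(G,\pi)$ consists of $R,H,\alpha,\beta$ as above and maps $\Delta:H\to H^{[2]}$, $\eps:H\to R$ with the following properties.
\begin{itemize}
\item[(Q1)] A differential deformation of the restriction map identifies each $H^{[n]}$ with $\Ci(G_n)\hh$. The maps $\alpha$, $\beta$, $\Delta$, $\eps$ are differential deformations of the pullbacks along $t$, $s$, the multiplication and the unit.
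\item[(Q2)] $(H,\Delta,\eps)$ is an $R$-coring for the completed tensor product.
\item[(Q3)] $\Delta(1)=1\ot1$, $\eps(1)=1$, and
\begin{gather*}
\Delta(h)(\beta(r)\ot1)=\Delta(h)(1\ot\alpha(r)),\qquad \Delta(hh')=\Delta(h)\Delta(h'),\\
\eps(hh')=\eps(h\,\alpha(\eps h'))=\eps(h\,\beta(\eps h')).
\end{gather*}
\item[(Q4)] $hh'-h'h\equiv\hbar\,\pi(dh,dh')$ modulo $\hbar^2$.
\end{itemize}
\end{defi}

Conditions (Q2) and (Q3) are the axioms of a left bialgebroid. Its \emph{Galois maps} are
\begin{equation}\label{galois}
h\ot h'\mapsto\Delta(h)(1\ot h'),\qquad h\ot h'\mapsto\Delta(h)(h'\ot1).
\end{equation}
They are defined on the completed tensor squares with the relations $h\beta(r)\ot h'=h\ot\beta(r)h'$ and $h\alpha(r)\ot h'=h\ot\alpha(r)h'$, respectively. Invertibility of the first is Schauenburg's Hopf condition \cite{Sch}.

\section{The motivating example: monoids}\label{s: monoids}

Let $\cA$ be a monoid in a monoidal category $(\cD,\ot,\mathbf 1)$. Right $\cA$-modules form a right-monoidal category in the sense of \cite{Sz}, with $X\ast Y=X\ot Y$ and unit object $\cA$. The comparison maps $X\to\cA\ast X$ and $X\ast\cA\to X$ are the unit and the action. Arrows from $\cA$ to its $(n+1)$-st $\ast$-power are the elements of $\cD(\mathbf 1,\cA^{\ot(n+1)})$, and we want these to be the quantum functions on $G_n$. To obtain completed tensor products we let the category depend on $n$.

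A \emph{system of monoids} consists of $\RR\hh$-linear monoidal categories $\cD_n$, $n\ge0$, monoids $\cA_0,\dots,\cA_n$ in $\cD_n$, and a linear strong monoidal functor $\cD_m\to\cD_n$ for each monotone map $u:\{0,\dots,m\}\to\{0,\dots,n\}$. These functors are required to compose, and to send $\cA_i$ to $\cA_{u(i)}$, up to coherent isomorphisms. Put
\[
O_n^+=\cD_n(\mathbf 1,\cA_0\ot\dots\ot\cA_n).
\]
An arrow $\mathbf 1\to Z$ can be \emph{inserted} into an arrow $\mathbf 1\to X\ot Y$ to give $\mathbf 1\to X\ot Z\ot Y$. An \emph{operation} is a map $O^+_{m_1}\times\dots\times O^+_{m_k}\to O^+_n$, $k\geq1$, obtained by transporting the arguments along monotone maps $u_1,\dots,u_k$, forming tensor products and insertions, and applying products and units of the monoids. Its \emph{classical counterpart} is the product of the pullbacks along the maps $G_n\to G_{m_i}$ induced by the $u_i$.

\begin{defi}\label{def: flat}
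The system is \emph{flat over $G$} if there are submodules $O_n\subset O_n^+$, stable under all operations, and isomorphisms $O_n\cong\Ci(G_n)\hh$ under which each operation is a differential deformation of its classical counterpart.
\end{defi}

\begin{pro}\label{pro: formal}
If a system of monoids is flat over $G$, then $R=O_0$ and $H=O_1$ carry a structure satisfying {\rm(Q1)--(Q3)} whose Galois maps are bijective.
\end{pro}
\begin{proof}
Write $h=a\ot b$ symbolically for an element of $H$, and define operations by
\begin{gather*}
(a\ot b)(a'\ot b')=aa'\ot b'b,\qquad \alpha(r)=r\ot1,\qquad\beta(r)=1\ot r,\\
\Delta(a\ot b)=a\ot1\ot b\in O_2,\qquad\eps(a\ot b)=ab,\\
c_n(h_1\ot\dots\ot h_n)=a_1\ot b_1a_2\ot\dots\ot b_{n-1}a_n\ot b_n\in O_n .
\end{gather*}
The product of $R$ is induced by that of $\cA_0$. No factors are interchanged here, so identities between such expressions follow from the monoid axioms.

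Both products are associative, and $\alpha$, $\beta$ are a homomorphism and an anti-homomorphism with commuting images. Lift $1$ to idempotents in $R$ and $H$. An idempotent operator that is the identity modulo $\hbar$ is the identity. Hence these idempotents are units and $\alpha$, $\beta$ preserve them. So does $\eps$, because $\eps\alpha=\id$. Multiplying the identifications by invertible series of functions, we arrange that the units are the constant function $1$.

Insertion into the $n$ gaps makes $O_n$ a right $H^{\ot n}$-module and $c_n$ a module map. Being polydifferential, the action and $c_n$ extend continuously to $\Ci(G^n)\hh$. Modulo $\hbar$ the map $c_n$ is restriction to $G_n$, so it is surjective. Let $r_1,\dots,r_N$ be the components of an embedding $M\to\RR^N$. The functions $r_k(s(g_i))-r_k(t(g_{i+1}))$ generate the ideal of $G_n$ in $\Ci(G^n)$, and $c_n$ kills their lifts $\beta(r_k)_i-\alpha(r_k)_{i+1}$. By successive approximation in $\hbar$, these lifts generate $\ker c_n$ as a right ideal. Since $\ker c_n$ is closed and contains all the relations, $c_n$ induces $H^{[n]}\cong O_n$. This proves (Q1).

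Under these isomorphisms $\Delta\ot\id$ and $\id\ot\Delta$ insert a unit, while $\eps\ot\id$ and $\id\ot\eps$ multiply two neighbouring factors. This is checked on decomposable tensors, and (Q2) follows. Next let $H$ act on $O_2$ from the outside, by $h\triangleright z=azb$. For $z=h'\ot h''$ we have
\[
\Delta(h)z=aa'\ot b'a''\ot b''b=h\triangleright c_2(z),
\]
so $\Delta(h)z=h\triangleright c_2(z)$ for all $z\in\Ci(G^2)\hh$. As $h\triangleright\Delta(h')=\Delta(hh')$ and the unit of $H$ acts as the identity, the conditions on $\Delta$ in (Q3) hold. The three expressions in the condition on $\eps$ all equal $aa'b'b$.

Finally, regard the maps (\ref{galois}) as maps $\Ci(G^2)\hh\to O_2$. Modulo $\hbar$ they are the pullbacks along $(g,g')\mapsto(gg',g')$ and $(g,g')\mapsto(gg',g)$. These are closed embeddings onto the pairs with equal sources and with equal targets, respectively. The argument used for $c_n$ shows that both maps are surjective and have the required kernels.
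\end{proof}

\section{Brace algebras and their comodules}\label{s: brace}

Our base rings are commutative dg algebras $\Om$ over $\RR$ with a complete descending filtration $\cF^\bullet$ by \emph{weight}. An $\Om$-module means a direct summand of the completion of a free graded module whose generators have integer weights. Linear maps and homotopies are $\Om$-linear and preserve the filtration. Direct sums and tensor products are completed, and $\ot$ is taken over $\Om$. A complex is a module with a differential obeying the Leibniz rule.

\begin{lem}\label{lem: contr}
A complex $C$ is contractible if there is a linear map $\mathsf h$ with $[d,\mathsf h]=1-\nu$ such that $\sum\nu^k$ converges pointwise. This applies if $C=\bigoplus_{k\ge0}C_k$, $dC_k\subset\bigoplus_{l\le k}C_l$, and each $C_k$ is contractible for the diagonal part of $d$.
\end{lem}
\begin{proof}
The map $\nu$ is a linear chain map, so $\mathsf h\sum\nu^k$ is a contraction. In the second case take for $\mathsf h$ the sum of the given contractions; then $\nu$ lowers $k$.
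\end{proof}

Let $\Br$ be the braces operad of \cite{KS,DW}. A $\Br$-algebra $V$ has $A_\infty$ operations $m_k$, with $m_1=d$, and braces $v\{w_1,\dots,w_k\}$. They make the tensor coalgebra
\[
\cH(V)=\bigoplus_{k\ge0}V[1]^{\ot k}
\]
a dg bialgebra \cite{GJ}. Its differential is the bar differential. The product of words $[v_1|\dots|v_p]$ and $[w_1|\dots|w_q]$ is the sum of their shuffles, where each $v_i$ may also absorb consecutive $w$'s into a brace. One-letter words are primitive, and their commutator defines the Lie bracket $[\,,]_V$ of $V$. A commutative dg algebra is a $\Br$-algebra with zero braces. Algebras over operads are not assumed to be unital, and we put $V^+=\Om\oplus V$.

A $\Ger_\infty$ structure on $B$ is a differential on the cofree coalgebra $\BAR B=\Ger^\vee(B)$. This consists of symmetric products, written $\odot$, of Lie words in $B$, and $b\odot b'$ has degree $|b|+|b'|-2$. An $\infty$-morphism $B\rightsquigarrow B'$ is a map of these dg coalgebras. By \cite{KS,Tam1} there is a quasi-isomorphism
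\[
\kappa:\Ger_\infty\to\Br
\]
inducing the usual identification on cohomology. Through $\kappa$ every $\Br$-algebra is a $\Ger_\infty$-algebra.

By \cite[Theorem 1.1]{DW} we may choose $\kappa$ to commute with twisting, and we do so. This means the following. Let $\mu$ be a Maurer--Cartan element divisible by $\hbar$ in an $\hbar$-adically complete $\Br$-algebra $D$. The twist $D^\mu$ has the same braces, and the differential of $\cH(D)$ is changed by the commutator with $[\mu]$. One twists $\Ger_\infty$ structures and $\infty$-morphisms by precomposing their Taylor coefficients with $e^\mu\odot-$. The assertion is that $\kappa^*(D^\mu)=(\kappa^*D)^\mu$.

For a dg Gerstenhaber algebra $B$, let $V(B)$ be the cobar construction of $\BAR B$ along $\kappa$ \cite[Chapter 11]{LV}. As a graded $\Br$-algebra it is free on $\BAR B$.

\begin{lem}\label{lem: V}
\begin{enumerate}
\item $V(B)$ is functorial for $\infty$-morphisms and commutes with base change. Morphisms of $\Br$-algebras $V(B)\to D$ correspond to $\infty$-morphisms $B\rightsquigarrow D$.
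\item If the bracket of $B$ is zero, the morphism $V(B)\to B$ corresponding to the identity is a homotopy equivalence of complexes.
\item For $b,b'\in B\subset V(B)$,
\[
d(b\odot b')=\pm db\odot b'\pm b\odot db'\pm[b,b']_B\pm[b,b']_{V(B)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the bar-cobar adjunction, and (3) is the definition of the differential. For (2), grade $V(B)$ by the number $k$ of letters from $B$. The diagonal parts are $(\Br\circ_\kappa\Ger^\vee)(k)\ot_{S_k}B^{\ot k}$. The first factor is acyclic for $k\ge2$ since $\kappa$ is a quasi-isomorphism \cite[Section 6.6]{LV}. By Lemma \ref{lem: contr} the inclusion $B\to V(B)$ is a homotopy equivalence, and it is a section of the map in question.
\end{proof}

Right dg comodules over $\cH=\cH(V)$ form a monoidal category under $\ot$. Let $\cD(V)$ be the Verdier quotient of its homotopy category by the totalizations of those short exact sequences which split as sequences of graded $\Om$-modules; compare \cite{Pos}. Tensor products, base change and corestriction along a morphism $V\to V'$ preserve such sequences. So $\cD(V)$ is monoidal with unit $\Om$, and base change and corestriction are strong monoidal functors.

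If $X$ is a comodule and $S$ is an $A_\infty$-algebra receiving a strict morphism from $V$, then $X\tw S$ denotes the twisted tensor product. Its differential is that of $X\ot S$ plus the terms in which the coaction splits off $k\geq1$ letters and $m_{k+1}$ multiplies them into $S$.

\begin{lem}\label{lem: D}
\begin{enumerate}
\item If the weights of $X$ and $V$ are non-negative, then $\cD(V)(\Om,X)=H^0(X\tw V^+)$.
\item Insertion is induced by an $\Om$-bilinear chain map between these complexes.
\item If $V\to S$ is a $\Br$-morphism to a unital commutative dg algebra, then $-\tw S$ is a strong monoidal functor from $\cD(V)$ to the homotopy category of dg $S$-modules.
\end{enumerate}
\end{lem}
\begin{proof}
There is a sequence of comodules
\[
0\to X\to X\ot\cH\to X\ot V[1]\ot\cH\to0 .
\]
The first map is the coaction. The second is the difference of the two ways of splitting off one letter, from $X$ or from $\cH$. For $X=\cH$ it is split exact as a sequence of graded left comodules. Cotensoring with $X$ shows that it is split exact as a sequence of graded modules for every $X$. Give the last term the quotient differential, and let $I(X)$ be the total complex of the last two terms. Then $X\to I(X)$ is invertible in $\cD(V)$. As a graded comodule $I(X)$ is cofree, so every map to it from one of the totalizations above is null-homotopic. Arrows to $X$ in $\cD(V)$ are therefore homotopy classes of maps to $I(X)$. The coinvariants of $I(X)$ form the complex $C(X)=X\tw V^+$, which proves (1).

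Give $C(Z)$ the trivial coaction. It then commutes with every comodule, and it has a tautological arrow to $Z$ in $\cD(V)$. This yields an arrow
\[
C(X\ot Y)\ot C(Z)\to X\ot Y\ot C(Z)\cong X\ot C(Z)\ot Y\to X\ot Z\ot Y .
\]
It is represented by a chain map to $I(X\ot Z\ot Y)$ with coinvariant image, which proves (2).

In (3) the twisting cochain $\chi:\cH\to S$ satisfies $\chi(ww')=\chi(w)\eps(w')+\eps(w)\chi(w')$, because the braces of $S$ vanish. Hence $(X\tw S)\ot_S(Y\tw S)=(X\ot Y)\tw S$. The totalizations are sent to contractible modules.
\end{proof}

\section{The monoid attached to the base}\label{s: base}

From now on $(G,\pi)$ is fixed. For a vector bundle $E$ on $M$, let $\Om(M,\Jet E)$ be the de Rham complex of its bundle of infinite jets with the Grothendieck connection. We write $y$ for the fibre coordinates of $\Jet\RR$ and $\xi$ for elements of $A^*$. The $y$'s, the $\xi$'s and the $1$-forms on $M$ have weight $1$, and $\hbar$ has weight $2$. Put
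\[
\Om_0=\Om(M)\hh,\qquad\cR=\Om(M,\Jet\RR)\hh,\qquad B=\Om(M,\Jet\wedge A^*)\hh .
\]
By (P2), $B$ is a dg Gerstenhaber algebra over $\Om_0$. Its differential is the connection plus $d_A$, and we take its bracket to be $\hbar[\,,]_*$. Let $V=V(B)$ and $\cH=\cH(V)$. Modulo $\hbar$ the bracket vanishes, so there is a $\Br$-morphism
\[
\tau_{\mathrm{cl}}:V/\hbar\to B/\hbar\to\cR/\hbar,
\]
in which the second arrow kills the $\xi$'s.

Let $P=\RR[y_1,\dots,y_m]$ with $m=\dim M$. Let $T$ be its Gerstenhaber algebra of multivector fields and $D$ its $\Br$-algebra of normalized polydifferential Hochschild cochains. Both are graded by weight, with $\partial/\partial y$ of weight $-1$. We use the following result of \cite[Theorems 3 and 4]{DTT}, whose proof does not depend on the choice of $\kappa$.
\begin{quote}
Let $\Xi$ be spanned by the symmetric products of Lie words whose letters lie in $P$, except for at most one letter per word in $\operatorname{Der}P$. Then $\Xi$ is a dg subcoalgebra of both $\BAR T$ and $\BAR D$, with the same differential, and the induced map from its cobar construction to $T$ is a quasi-isomorphism.
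\end{quote}
We take the cobar construction $Y$ of $\Xi$ in $\Ger_\infty$-algebras. Filtering by the number of letters shows that it is quasi-isomorphic to the one in Gerstenhaber algebras, which is used in \cite{DTT}. We obtain strict $\Ger_\infty$-morphisms
\begin{equation}\label{zigzag}
T\stackrel{p}{\longleftarrow}Y\stackrel{q}{\longrightarrow}D
\end{equation}
in which $p$ is a surjective quasi-isomorphism. They are equivariant for $GL_m$ and for $\operatorname{Der}P$, which acts letter by letter.

An exponential map on $M$ identifies $\Jet\RR$ with the completion of the bundle associated to $P$ and the frame bundle. In a local frame the Grothendieck connection becomes $d+\omega$, where $\omega$ is a Maurer--Cartan $1$-form of weight $\geq0$ with values in formal vector fields. The same formula defines flat connections on the completed bundles associated to $T$, $Y$ and $D$. Let $\hat T$, $\hat Y$, $\hat D$ be their total de Rham complexes. Then (\ref{zigzag}) gives $\Om(M)$-linear morphisms between them.

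\begin{lem}\label{lem: U}
There is an $\Om(M)$-linear $\infty$-morphism $\cU:\hat T\rightsquigarrow\hat D$ whose restriction to $\Om(M,\Jet\RR)$ is the strict inclusion of $0$-cochains.
\end{lem}
\begin{proof}
Since $GL_m$ is reductive, $p$ has an equivariant graded section and $\ker p$ has an equivariant contraction $\mathsf h$. On the kernel of $\hat Y\to\hat T$ the operator $1-[d,\mathsf h]$ raises the form degree. This kernel is therefore contractible by Lemma \ref{lem: contr}. Construct an $\infty$-morphism $\hat T\rightsquigarrow\hat Y$, right inverse to $p$, by induction on the arity of its Taylor coefficients. At each step the obstruction is a cocycle with values in the kernel, and the contraction removes it. Let $\cU$ be the composite with $q$.

On jets of functions the Taylor coefficients of arity $\ge2$ vanish, since their values would have negative degree. If $r$ is such a jet, the $0$-form part of its lift to $\hat Y$ differs from the generator $r\in\Xi$ by a fibrewise boundary. The remaining parts have negative degree in $Y$. As $D$ has no negative degrees, $\cU_1(r)=r$.
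\end{proof}

\begin{pro}\label{pro: tau}
There is an $\Om_0$-linear map $\tau:V\to\cR$ of degree $0$ such that
\begin{enumerate}
\item $\tau\equiv\tau_{\mathrm{cl}}$ modulo $\hbar$;
\item $\tau(\xi\odot\xi')\in\hbar^2\cR$ for jets $\xi,\xi'$ of sections of $A^*$;
\item if $v_1$ lies in $\fm=\ker\tau$, then so do $m_k(v_1,\dots,v_k)$ and $v\{v_1,\dots,v_k\}$, for all $k\ge1$ and all $v,v_2,\dots,v_k\in V$.
\end{enumerate}
\end{pro}
\begin{proof}
The jet of $\hbar\pi_M$ is a Maurer--Cartan element of $\hat T\hh$ of weight $\geq0$. Let $\mu\in\hbar\hat D\hh$ be its image under $\cU$. By (P2), the assignment $\xi\mapsto\hbar\rho_*(\xi)$ and the identity on functions define a morphism $B\to\hat T\hh^{\hbar\pi_M}$. Compose it with the twist of $\cU$. Since $\kappa$ commutes with twisting, Lemma \ref{lem: V} gives a $\Br$-morphism
\[
\varphi:V\to\hat D\hh^{\mu}.
\]
By Lemma \ref{lem: U} it reduces to $\tau_{\mathrm{cl}}$ modulo $\hbar$. It sends $\xi\odot\xi'$ to a multiple of $\hbar^2$.

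The element $\mu$ may have a component $\mu_0$ of arity $0$, which is a $2$-form in $\cR$. We remove it as in \cite{CFT}. For a $1$-form $a\in\hbar\cR$ put $E_a(c)=\sum_{k\geq0}c\{a,\dots,a\}$, with $k$ copies of $a$. As $a$ takes no arguments, $E_a$ preserves the braces and $E_aE_{a'}=E_{a+a'}$. It is an isomorphism from the twist by $\mu$ to the twist by $\mu'=E_a(\mu)\pm da$, and $\mu'_0\equiv\mu_0\pm da$ modulo $\hbar^{n+1}$ when $\hbar^n$ divides $a$. Suppose that $\hbar^n$ divides $\mu_0$. The arity $0$ part of the Maurer--Cartan equation shows that the coefficient of $\hbar^n$ is closed. It is exact, because $\Om(M,\Jet\RR)$ has cohomology only in degree $0$. By induction there is an $a$ with $\mu'_0=0$.

Let $\tau$ be the arity $0$ component of $E_a\varphi$. Properties (1) and (2) are clear. Since $\mu'_0=0$, the cochains of positive arity in $\hat D\hh^{\mu'}$ have the closure property (3), and so does their preimage $\fm$.
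\end{proof}

By (1), $\tau$ is invertible on $\cR\subset V$, so $\fm$ is a graded direct summand. Define
\[
\cA=\Om_0\oplus(\fm[1]\ot\cH)\ \subset\ \cH,
\]
the span of the empty word and the words whose first letter is in $\fm$. It is a right coideal. By (3) it is a subcomplex. It is also a subalgebra, because each term in the product of $[v_1|\cdots]$ and $[w_1|\cdots]$ begins with $v_1$, with $w_1$ or with some $v_1\{w_1,\dots,w_k\}$. Thus $\cA$ is a monoid in $\cD(V)$. Note that $\cH/\cA\cong\cR[1]\ot\cH$ is cofree as a graded comodule.

\section{The action of jets of sections}\label{s: action}

Let $J$ be the space of infinite jets of local sections of $s$. The product of sections, determined by $l_{\sigma\sigma'}=l_\sigma l_{\sigma'}$, makes $J$ a category with objects $M$, and evaluation is a functor $J\to G$. Let $J_n$ be its nerve. Exponential maps on $G$ and $M$ compatible with $s$ identify $J_n\to G_n$ with a countable product of vector bundles. Let $\Om(J_n)$ consist of the forms that involve finitely many fibre coordinates and are polynomial in them. By the chain rule this algebra is independent of the choices, and the maps of the nerve preserve it.

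Put $\Om_n=\Om(J_n)\hh$. The $1$-forms pulled back from $G_n$ have weight $1$. The fibre coordinates and their differentials have weight $0$. Let $B_i$ be the base change of $B$ to $\Om_n$ along the vertex $x_i$.

Let $j$ be the jet of $\sigma$ at $x$, and let $g=\sigma(x)$. For $\xi\in A^*_{t(g)}$ define a covector $\theta_\xi\in T^*_gG$ by
\[
\theta_\xi(v)=\langle\xi,(v-\sigma_*s_*v)g^{-1}\rangle .
\]
It depends polynomially on $j$. The covectors $l_\sigma^*\theta_\xi$ are conormal to $M$. So for a bisection, (P1) and (P3) give
\begin{equation}\label{Lambda}
\Lambda_\sigma(\xi,\xi')=-\pi(\theta_\xi,\theta_{\xi'}).
\end{equation}
For an arbitrary section we use (\ref{Lambda}) to define $\Lambda_\sigma$ as a section of $(t\sigma)^*\!\wedge^2A$. The map $l_\sigma$ commutes with right translations, so it induces a morphism of Lie algebroids $\Ad_\sigma$ covering $t\sigma$.

\begin{pro}\label{pro: action}
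There is an $\infty$-morphism $F:B_0\rightsquigarrow B_1$ over $\Om_1$ with the following properties.
\begin{enumerate}
\item It restricts to the identity on unit jets, and its three pullbacks to $\Om_2$ satisfy $F_{12}F_{01}=F_{02}$.
\item Its linear term $f$ is a unital algebra map, and $F\equiv f$ modulo $\hbar$. Modulo the $y$'s, $f(\xi)=\Ad^*\xi+\theta_\xi$.
\item $F(\xi\odot\xi')=f(\xi)\odot f(\xi')\pm\hbar\Lambda(\xi,\xi')$.
\end{enumerate}
\end{pro}
\begin{proof}
First let $\sigma$ be a single bisection. Applying $l_{\sigma*}$ to the definition of $\delta$ and to $[\pi,\pi]=0$, and composing two translations, we find
\begin{equation}\label{cocycle}
\begin{gathered}
\Ad_\sigma\delta\Ad_\sigma^{-1}=\delta+[\Lambda_\sigma,-],\qquad
\delta\Lambda_\sigma+\tfrac12[\Lambda_\sigma,\Lambda_\sigma]=0,\\
\Lambda_{\sigma\sigma'}=\Lambda_\sigma+\Ad_\sigma\Lambda_{\sigma'}.
\end{gathered}
\end{equation}
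A symmetric multiderivation of $\Gamma(\wedge A^*)$ defines a coderivation of $\BAR\Gamma(\wedge A^*)$ whose only Taylor coefficient is on products of one-letter words. This assignment preserves Lie brackets. By the Leibniz rule its image commutes with the coderivation of the commutative product. It applies to $d_A$, to $\gamma=[\,,]_*$, and to $\Lambda=\Lambda_\sigma$ acting as a biderivation by contraction. With the signs of \cite{Roy}, the twisting formula for Lie bialgebroids reads
\[
e^{\hbar\operatorname{ad}\Lambda}(d_A+\hbar\gamma)=d_A+\hbar\gamma_\Lambda-\hbar^2\bigl(\delta\Lambda+\tfrac12[\Lambda,\Lambda]\bigr),
\]
where $\gamma_\Lambda$ is the bracket dual to $\delta+[\Lambda,-]$. By (\ref{cocycle}) the last term vanishes, and $\Ad_\sigma^*$ carries $\gamma_\Lambda$ to $\gamma$. Hence
\begin{equation}\label{F}
F_\sigma=\Ad_\sigma^*\circ\, e^{\hbar\Lambda_\sigma}
\end{equation}
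is an $\infty$-morphism between the restrictions of $(\Gamma(\wedge A^*)\hh,d_A,\hbar\gamma)$ to the two open sets concerned. The biderivations $\Lambda$ commute with one another, so the last equation in (\ref{cocycle}) gives $F_{\sigma\sigma'}=F_{\sigma'}F_\sigma$.

A family of bisections parametrized by a manifold $N$ is a single bisection of the Poisson groupoid $(N\times N)\times G$, where the pair groupoid carries the zero Poisson structure. Its Lie algebroid is $TN\times A$. Here $\Lambda$ is computed for each parameter separately, and $\Ad^*\xi$ acquires the term $\langle\xi,(d_N\sigma)\sigma^{-1}\rangle$. So (\ref{F}) is an $\Om(N)$-linear $\infty$-morphism of $\Gamma(\wedge(TN\times A)^*)\hh$. For a map $x:N\to M$, the completion of this algebra along the graph of $x$ is the base change of $B$ along $x$. The completion of (\ref{F}) depends only on the map $N\to J$ given by the jets of the family along $x$. Along the graph we have $\langle\xi,(d_N\sigma)\sigma^{-1}\rangle=\theta_\xi$. This proves the proposition for families of invertible jets.

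To extend $F$, factor (\ref{F}) into three maps of graded coalgebras. First pull sections of $\wedge A^*$ back along $t\sigma$. Then apply $e^{\hbar\Lambda_\sigma}$ on sections of $(t\sigma)^*\!\wedge A^*$. Finally apply the bundle map $\Ad_\sigma^*$. None of these steps inverts $t\sigma$. By (\ref{Lambda}), modulo any given weight their coefficients are polynomial in finitely many jet coordinates and their differentials. So they define a filtered map of coalgebras over $\Om_1$ satisfying (2) and (3).

Every arrow lies on a local bisection, so the invertible jets are a non-empty Zariski open subset of each fibre of $J\to G$. Compatibility with the differentials and the equations in (1) are polynomial identities modulo each weight. They hold on families of invertible jets, and therefore they hold identically.
\end{proof}

Over $\Om_n$ we now have $\Br$-algebras $V_i=V(B_i)$ and morphisms $F_{ik}:V_i\to V_k$ for $i\le k$, which compose strictly. Let $\cD_n=\cD(V_n)$. Let $\cA_i$ be the base change of $\cA$ along $x_i$, regarded as a comodule algebra over $\cH(V_n)$ by means of $F_{in}$. A monotone map $u$ acts by base change along $J_n\to J_m$ followed by corestriction along $F_{u(m)n}$. This is a system of monoids.

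\section{Flatness}\label{s: flat}

Put $X_n=\cA_0\ot\dots\ot\cA_n$. The counits and the projection $V_n^+\to\Om_n$ define a split surjection of complexes $X_n\tw V_n^+\to\Om_n$. Let $K_n$ be its kernel, and let
\[
O_n=H^0(K_n)\subset O_n^+ .
\]
Apply Lemma \ref{lem: D}(3) to the zero morphism $V_n\to\Om_n$. It shows that the maps $O_n^+\to H^0(\Om_n)$ turn operations into products of pullbacks. Their kernels $O_n$ are therefore stable under all operations.

Let $\Om^v=\Om_n/\cF^1=B_n/\cF^1$ be the algebra of polynomial forms along the fibres of $J_n\to G_n$. The Euler homotopy contracts it onto $\Ci(G_n)$, linearly over that ring. The $\Br$-morphism $V_n\to\Om^v$ kills the images of all the copies of $\fm$, by Proposition \ref{pro: tau}(1). So the counits $\cA_i\tw\Om^v\to\Om^v$ are morphisms of dg algebras. By Lemma \ref{lem: D}(3), applied after base change to $\Om^v$, we obtain \emph{symbol maps}
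\[
O_n\to H^0(\Om^v)=\Ci(G_n)
\]
which turn every operation into its classical counterpart.

A bar over a complex will mean that we reduce it modulo $\hbar$ and pass to the associated graded for the weight. Thus $\bar\Om_n$ is generated over $\Om^v$ by closed $1$-forms spanning $T^*G_n$. The algebra $\bar B$ is freely generated over $\bar\Om_0$ by the $y$'s and $\xi$'s, with
\begin{equation}\label{linear}
d\xi=0,\qquad dy=\rho^*y-dx .
\end{equation}
Here $\rho$ is the anchor of $A$, and $dx$ is the $1$-form on $M$ corresponding to $y$.

\begin{lem}\label{lem: koszul}
The complex $\bar K_n$ is $\bar\Om_n$-linearly homotopy equivalent to
\[
Z_n=\bar B_n\ot\Sym(z_0,\dots,z_n),\qquad dz_i=f_{in}(\xi),
\]
where $z_i$ runs through a copy of $x_i^*A^*$ of degree $0$ and weight $1$. The projection $Z_n\to\Om^v$ is an $\Om^v$-linear homotopy equivalence, and the composite $\bar K_n\to\Om^v$ induces the symbol map.
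\end{lem}
\begin{proof}
\emph{The case of one factor.} The map $\eps\ot\tau^+$ is a graded split surjection of complexes $\bar\cA\tw\bar V^+\to\bar\cR^+$. Grade its kernel by the total number $k\geq1$ of letters, including the one in $\bar V^+$. The diagonal part is the cone of the identity of $\bar\fm\ot\bar V^{\ot(k-1)}$, up to a shift. By Lemma \ref{lem: contr} the map is a homotopy equivalence.

By Lemma \ref{lem: V}(2) and Lemma \ref{lem: contr}, applied to the word length in $\bar\cA$, we may replace $\bar V^+$ with $\bar B^+$. Since $\bar B$ is unital, $\bar B^+=\bar B\times\bar\Om_0$ as algebras, and likewise for $\bar\cR^+$. The equivalence therefore splits into two:
\begin{equation}\label{two}
\bar\cA\tw\bar B\simeq\bar\cR,\qquad\bar\cA\simeq\bar\Om_0 .
\end{equation}

The dg $\bar B$-module $\bar\cA\tw\bar B$ is graded projective. Its weights are non-negative, and its degrees are bounded above in each weight. Filtering the generators by increasing weight and then by decreasing degree shows that it is a semi-projective resolution of $\bar\cR$. The Koszul complex $\bar B\ot\Sym(z)$ with $dz=\xi$ is another one. So the two are $\bar B$-linearly homotopy equivalent, compatibly with their maps to $\bar\cR$.

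\emph{The general case.} As above, we may replace $\bar X_n\tw\bar V_n^+$ with
\[
\bar X_n\tw\bar B_n^+=(\bar X_n\tw\bar B_n)\times\bar X_n .
\]
By (\ref{two}) the counit $\bar X_n\to\bar\Om_n$ is a homotopy equivalence, so $\bar K_n\simeq\bar X_n\tw\bar B_n$. By Lemma \ref{lem: D}(3) this is the tensor product over $\bar B_n$ of the base changes of $\bar\cA\tw\bar B$ along the maps $f_{in}$. Replacing each factor with the Koszul complex gives $Z_n$.

The dg algebra $Z_n$ is the graded symmetric algebra over $\Om^v$ on its weight one part $L$. The module $L$ is generated by $y,z_0,\dots,z_n$ in degree $0$, and by $x_n^*A^*$ and $T^*G_n$ in degree $1$. Modulo vertical $1$-forms, (\ref{linear}) and Proposition \ref{pro: action}(2) give
\[
dz_n=\xi,\qquad dy=\rho^*y-dx_n,\qquad dz_i=\Ad^*\xi+\theta^i_\xi\quad(i<n),
\]
where $\theta^i$ belongs to the arrow $g_{i+1}\cdots g_n$. These $n$ arrows have the common source $x_n$ and parametrize $G_n$. Hence $dx_n$ and the $\theta^i$ form a coframe of $G_n$. The restriction of $\theta^i$ to $\ker dx_n$ does not depend on the jets, so the displayed map on generators has a polynomial inverse. Consequently $L$ is freely generated over $\Om^v$ by the degree $0$ generators and their differentials. It is contractible, and so are its positive symmetric powers.
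\end{proof}

\begin{pro}\label{pro: flat}
The system of monoids of Section \ref{s: action} is flat over $G$.
\end{pro}
\begin{proof}
The $\Ci(G_n)$-module $\bar K_n$ is projective. A filtered lift of it identifies $K_n$ with the completion of $\bar K_n[\hbar]$, linearly over $\Ci(G_n)\hh$. The differential becomes $\bar d+d'$, where $d'$ is a differential operator of order at most $1$ over $\Ci(G_n)$, in the sense of iterated commutators. Each term of $d'$ raises the weight or is divisible by $\hbar$. So $d'$ raises the equivalent filtration in which $\hbar$ has weight $3$.

By Lemma \ref{lem: koszul} there is a $\Ci(G_n)$-linear deformation retraction of $\bar K_n$ onto $\Ci(G_n)$ that preserves weights. The homological perturbation lemma gives mutually inverse homotopy equivalences
\[
\mathsf i_n:\Ci(G_n)\hh\to K_n,\qquad \mathsf p_n:K_n\to\Ci(G_n)\hh .
\]
The transferred differential vanishes for degree reasons. Thus $O_n\cong\Ci(G_n)\hh$, and reduction modulo $\hbar$ is the symbol map.

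Modulo any given weight the perturbation series are finite, so $\mathsf i_n$ and $\mathsf p_n$ are differential operators. By Lemma \ref{lem: D}(2) each operation is induced by a filtered chain map which is multilinear over the rings of functions. Composing it with the $\mathsf i_{m}$ and with $\mathsf p_n$ shows that the coefficients of the operation are polydifferential. Its constant term is its classical counterpart, by the property of the symbol maps.
\end{proof}

\section{The classical limit}\label{s: limit}

Propositions \ref{pro: formal} and \ref{pro: flat} provide a bialgebroid $H$. Define a bivector field $\pi'$ on $G$ by $hh'-h'h\equiv\hbar\,\pi'(dh,dh')$ modulo $\hbar^2$. In this section a \emph{universal constant} is a non-zero real number that depends only on the sign and normalization conventions, and $\doteq$ means equality up to such a constant.

\begin{lem}\label{lem: limit}
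Let $j$ be an invertible jet through $g$. For $\xi,\xi'\in A^*_{t(g)}$ and $r\in\Ci(M)$,
\[
\pi'(\theta_\xi,t^*dr)\doteq\pi(\theta_\xi,t^*dr),\qquad
\pi'(\theta_\xi,\theta_{\xi'})\doteq\pi(\theta_\xi,\theta_{\xi'}).
\]
\end{lem}
\begin{proof}
\emph{Reduction to leading terms.} Change the base along the evaluation $\Om_1\to\RR\hh$ at $j$, and pass to the associated graded for the weight, keeping $\hbar$. Let $K^j$ be the resulting form of $K_1$. Then $E=H^0(K^j)$ is an algebra graded by weight. By Lemma \ref{lem: koszul}, $K^j/\hbar$ is equivalent to the symmetric algebra on a two-term complex with surjective differential. Its cohomology is therefore concentrated in degree $0$. So the same holds for $K^j$, and $E$ has no $\hbar$-torsion. The part $E_0$ is spanned by the class $e$ with symbol $1$.

Now let $K'=\bar K_1\ot_{\Om^v}\RR$, again evaluating at $j$. This is a complex over $\wedge T_g^*G$. Its weight one part is acyclic by Lemma \ref{lem: koszul}, and it is an extension of $K^j_1$ by $T_g^*G\ot K^j_0$. The connecting map is thus an isomorphism
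\[
\partial:E_1\to T_g^*G .
\]
Let $h\in\Ci(G)$ vanish at $g$. Write $\mathsf i_1(h)=h\,\mathsf i_1(1)+w$ with $w\in\cF^1K_1$. Then $dw=-dh\cdot\mathsf i_1(1)$. Hence $h$ has a leading term $\hat h\in E_1$, and $\partial\hat h=-dh(g)$. For two such functions, comparison of the terms of weight $2$ gives
\begin{equation}\label{comm}
[\hat h,\hat h']=\hbar\,\pi'(dh,dh')(g)\,e .
\end{equation}
Here cohomologous cocycles have the same leading class, because $H^{-1}(K^j)=0$. It remains to compute commutators in $E_1$.

\emph{Explicit classes.} From here on all objects are the graded ones at $j$. As $j$ is invertible, $F$ identifies $V_0$ with $V_1$; call this algebra $V$. The monoids $\cA_0,\cA_1\subset\cH(V)$ are defined by $\tau_0=\tau$ and $\tau_1=\tau F$, whose targets now lie in degree $0$. For a cocycle $v\in V^1$ the element
\[
\langle v\rangle=[v]\ot1-1\ot[v]\in\cA_0\ot\cA_1
\]
is a coinvariant cocycle, and so defines a class in $E$.

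Let $\cA_i'$ be the total complex of $\cH\to\cH/\cA_i$. It is an $\cA_i$-bimodule in comodules, and $\cA_i\to\cA_i'$ is invertible in $\cD(V)$. For $u\in V^0$, the image of $[u]$ in $\cH/\cA_i$ is a coinvariant cocycle of degree $0$ in $\cA_i'$. Tensoring it with the unit of the other monoid gives classes $\alpha\langle u\rangle$ for $i=0$ and $\beta\langle u\rangle$ for $i=1$. They depend only on $\tau_0(u)$ and on $\tau_1(u)$, respectively. We have
\begin{equation}\label{rules}
\begin{gathered}
{}[\langle v\rangle,\langle v'\rangle]=\langle[v,v']_V\rangle,\qquad
[\langle v\rangle,\alpha\langle u\rangle]=\alpha\langle[v,u]_V\rangle,\\
\langle du\rangle\doteq\alpha\langle u\rangle-\beta\langle u\rangle .
\end{gathered}
\end{equation}
The first two follow from the rule $(a\ot b)(a'\ot b')=aa'\ot b'b$. The third expresses the boundary of the coinvariant element $[u]\ot1-1\ot[u]$ of $\cH\ot\cH\subset\cA_0'\ot\cA_1'$.

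Let $1_B\in V^0$ be the unit of $B$. By (\ref{rules}), $\alpha\langle1_B\rangle=\beta\langle1_B\rangle$. In the twisted complex that defines the symbol, the boundary of $[1_B]\in\cH$ is, up to signs, the empty word plus the image of $[1_B]$ in $\cH/\cA_0$. Hence $\alpha\langle1_B\rangle\doteq e$.

Let $y$ be the linear part of $r$ at $t(g)$. Both $\langle\xi\rangle$ and $\alpha\langle y\rangle$ lie in $E_1$. Lift their representatives over $\wedge T_g^*G$. The differentials of the lifts are given by the $1$-form terms in $f(\xi)=\Ad^*\xi+\theta_\xi$ and in (\ref{linear}). Therefore
\begin{equation}\label{partial}
\partial\langle\xi\rangle\doteq\theta_\xi,\qquad\partial\,\alpha\langle y\rangle\doteq t^*dr .
\end{equation}

\emph{The commutators.} In the graded algebra $B$ we have $d\xi=0$, $dy\in A^*$, $[\xi,\xi']_B=0$ and $[\xi,y]_B\doteq\hbar\langle\xi,\delta r\rangle1_B$. By Proposition \ref{pro: tau}(2) and Proposition \ref{pro: action}(3),
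\[
\tau_0(\xi\odot\xi')=0,\qquad\tau_1(\xi\odot\xi')\doteq\hbar\Lambda(\xi,\xi').
\]
Since $\tau_0$ kills boundaries, Lemma \ref{lem: V}(3) gives $\tau_0[\xi,y]_V\doteq\hbar\langle\xi,\delta r\rangle$. It also gives $[\xi,\xi']_V\doteq d(\xi\odot\xi')$. So (\ref{rules}) yields
\[
[\langle\xi\rangle,\alpha\langle y\rangle]\doteq\hbar\langle\xi,\delta r\rangle\,e,\qquad
[\langle\xi\rangle,\langle\xi'\rangle]\doteq\hbar\Lambda(\xi,\xi')\,e .
\]
By (P2) we have $\langle\xi,\delta r\rangle\doteq\pi(\theta_\xi,t^*dr)$, and $\Lambda$ is given by (\ref{Lambda}). The lemma now follows from (\ref{comm}) and (\ref{partial}).
\end{proof}

\begin{thm}\label{thm: main}
Every Poisson groupoid has a quantization in the sense of Definition \ref{def: quant}, with both Galois maps bijective.
\end{thm}
\begin{proof}
Only (Q4) remains to be shown. Let $c$ and $c'$ be the universal constants in the two formulas of Lemma \ref{lem: limit}. To compare them, take the pair groupoid of the symplectic plane and the bisection with $t\sigma(x)=\lambda x$, at the origin. There $\theta_\xi=t^*\xi-\lambda s^*\xi$. As $\lambda\to0$, both formulas compute $\pi'(t^*\xi,t^*\xi')$. Hence $c=c'$.

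Return to $G$, and choose a bisection $\sigma$ through $g$. The $\theta_\xi$ span the conormal space of its image. They span $T_g^*G$ together with the covectors $s^*dr$, and also together with the covectors $t^*dr$. Both $\pi$ and $\pi'$ vanish on the pairs $(t^*dr,s^*dr')$, by (P1) and because $\alpha$ and $\beta$ have commuting images. By the first formula of the lemma, every $t^*dr$ is therefore in the kernel of $\pi'-c\pi$. By the second formula, $\pi'=c\pi$. Rescaling $\hbar$ gives (Q4).
\end{proof}

For a symplectic groupoid the theorem quantizes the dual pair formed by the source and the target.

\begin{cor}
Let $G\rightrightarrows M$ be a symplectic groupoid with connected source fibres. Then $G$ has a quantization in which $\alpha(R)$ and $\beta(R)$ are the commutants of each other in $H$.
\end{cor}
\begin{proof}
The Hamiltonian vector fields of the functions $s^*r$ span $\ker t_*$. If $h$ commutes with $\beta(R)$, its leading term is therefore of the form $t^*r$. Subtract $\alpha(r)$, divide by $\hbar$ and repeat. This shows that $h\in\alpha(R)$. The other case is symmetric.
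\end{proof}

In the algebraic setting no Fr\'echet completion is needed, and the result can be stated in the language of \cite{Sz}.

\begin{thm}
Let $G\rightrightarrows M$ be a Poisson groupoid in smooth affine complex varieties, with smooth source map. Then Theorem \ref{thm: main} holds with regular functions in place of smooth functions and with $\hbar$-adic tensor products. For each $N$, the left $R/\hbar^N$-modules thus carry a closed left-monoidal structure with invertible associator, which reduces to that of $\mathcal O(G)$ modulo $\hbar$.
\end{thm}
\begin{proof}
Partitions of unity were used for three purposes: to make modules of sections projective, to choose formal exponential maps, and to generate the ideal of $G_n$ in $G^n$. The first holds on any affine variety. So does the second, since torsors under pro-unipotent groups with vector bundle quotients are trivial there. For the third take a closed embedding of $M$ in an affine space. The map $F$ of Proposition \ref{pro: action} is given by algebraic formulas, and its identities can be checked on holomorphic families of local bisections. The remaining arguments apply without change. Modulo $\hbar^N$ we obtain an ordinary bialgebroid with bijective Galois maps. The last assertion follows from the left-handed version of \cite[Section 3]{Sz}.
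\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} Y. Ait Mohamed, M. Mayrand, \emph{Integration and quantization of 1-shifted coisotropics}, arXiv:2610.10151.

\bibitem{CL} A. Cabrera, G. G. Ledesma Valenotti, \emph{Associative half-densities on symplectic groupoids and quantization}, arXiv:2604.08201.

\bibitem{Cal} D. Calaque, \emph{Formality for Lie algebroids}, Comm. Math. Phys. 257 (2005) 563--578.

\bibitem{CPTVV} D. Calaque, T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted Poisson structures and deformation quantization}, J. Topol. 10 (2017) 483--584.

\bibitem{CFT} A. S. Cattaneo, G. Felder, L. Tomassini, \emph{From local to global deformation quantization of Poisson manifolds}, Duke Math. J. 115 (2002) 329--352.

\bibitem{DTT} V. Dolgushev, D. Tamarkin, B. Tsygan, \emph{The homotopy Gerstenhaber algebra of Hochschild cochains of a regular algebra is formal}, J. Noncommut. Geom. 1 (2007) 1--25; arXiv:math/0605141.

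\bibitem{DW} V. Dolgushev, T. Willwacher, \emph{Operadic twisting -- with an application to Deligne's conjecture}, J. Pure Appl. Algebra 219 (2015) 1349--1428; arXiv:1207.2180.

\bibitem{EK1} P. Etingof, D. Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math. 2 (1996) 1--41.

\bibitem{EK2} P. Etingof, D. Kazhdan, \emph{Quantization of Poisson algebraic groups and Poisson homogeneous spaces}, in: Sym\'etries quantiques (Les Houches, 1995), North-Holland, 1998.

\bibitem{EV} P. Etingof, A. Varchenko, \emph{Solutions of the quantum dynamical Yang--Baxter equation and dynamical quantum groups}, Comm. Math. Phys. 196 (1998) 591--640.

\bibitem{GJ} E. Getzler, J. D. S. Jones, \emph{Operads, homotopy algebra and iterated integrals for double loop spaces}, arXiv:hep-th/9403055.

\bibitem{KSz} L. Kadison, K. Szlach\'anyi, \emph{Bialgebroid actions on depth two extensions and duality}, Adv. Math. 179 (2003) 75--121.

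\bibitem{Kar} A. Karabegov, \emph{Formal symplectic groupoid of a deformation quantization}, Comm. Math. Phys. 258 (2005) 223--256.

\bibitem{Kon} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003) 157--216.

\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Deformations of algebras over operads and the Deligne conjecture}, in: Conf\'erence Mosh\'e Flato 1999, Vol. I, Kluwer, 2000.

\bibitem{Kos} Y. Kosmann-Schwarzbach, \emph{Exact Gerstenhaber algebras and Lie bialgebroids}, Acta Appl. Math. 41 (1995) 153--165.

\bibitem{LV} J.-L. Loday, B. Vallette, \emph{Algebraic Operads}, Springer, 2012.

\bibitem{Lu} J.-H. Lu, \emph{Hopf algebroids and quantum groupoids}, Internat. J. Math. 7 (1996) 47--70.

\bibitem{MX} K. Mackenzie, P. Xu, \emph{Lie bialgebroids and Poisson groupoids}, Duke Math. J. 73 (1994) 415--452.

\bibitem{MS} V. Melani, P. Safronov, \emph{Derived coisotropic structures II: stacks and quantization}, Selecta Math. 24 (2018) 3119--3173.

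\bibitem{Pos} L. Positselski, \emph{Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence}, Mem. Amer. Math. Soc. 212 (2011).

\bibitem{Pri} J. P. Pridham, \emph{Quantisation of derived Poisson structures}, Geom. Topol. 29 (2025).

\bibitem{PS} J. Pulmann, P. \v{S}evera, \emph{Quantization of Poisson Hopf algebras}, Adv. Math. 401 (2022).

\bibitem{Roy} D. Roytenberg, \emph{Quasi-Lie bialgebroids and twisted Poisson manifolds}, Lett. Math. Phys. 61 (2002) 123--137.

\bibitem{Saf} P. Safronov, \emph{Poisson--Lie structures as shifted Poisson structures}, Adv. Math. 381 (2021).

\bibitem{Sch} P. Schauenburg, \emph{Duals and doubles of quantum groupoids ($\times_R$-Hopf algebras)}, Contemp. Math. 267 (2000) 273--299.

\bibitem{Sz} K. Szlach\'anyi, \emph{Skew-monoidal categories and bialgebroids}, Adv. Math. 231 (2012) 1694--1730.

\bibitem{Tak} M. Takeuchi, \emph{Groups of algebras over $A\otimes\overline A$}, J. Math. Soc. Japan 29 (1977) 459--492.

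\bibitem{Tam1} D. Tamarkin, \emph{Formality of chain operad of little discs}, Lett. Math. Phys. 66 (2003) 65--72.

\bibitem{Tam2} D. Tamarkin, \emph{Quantization of Lie bialgebras via the formality of the operad of little disks}, Geom. Funct. Anal. 17 (2007) 537--604.

\bibitem{Wei1} A. Weinstein, \emph{Coisotropic calculus and Poisson groupoids}, J. Math. Soc. Japan 40 (1988) 705--727.

\bibitem{Wei2} A. Weinstein, \emph{Noncommutative geometry and geometric quantization}, in: Symplectic Geometry and Mathematical Physics, Progr. Math. 99, Birkh\"auser, 1991.

\bibitem{Xu1} P. Xu, \emph{On Poisson groupoids}, Internat. J. Math. 6 (1995) 101--124.

\bibitem{Xu2} P. Xu, \emph{Quantum groupoids}, Comm. Math. Phys. 216 (2001) 539--581.

\end{thebibliography}

\end{document}
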